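# Shortest vectors of random cyclotomic module lattices: the Poisson law in every rank at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For module lattices over cyclotomic fields of growing degree $d$, the Gaussian heuristic for the shortest vector was known when the rank is at least 11. We prove it for every fixed rank $t\ge2$, and we determine the limit law. After normalization, the volumes of the balls reaching the shortest vectors converge to a Poisson process. The same law holds for $q$-ary module lattices with prime modulus $q\ge d^{3t^2}$. The proof needs no moment beyond the second, which is taken only over typical vectors.

## I. Introduction

### A. Gaussian heuristic in small rank

Let $\Lambda$ be a lattice of dimension $n$, and let $\mathrm{gh}(\Lambda)$ be the radius of the ball whose volume is the covolume of $\Lambda$. The Gaussian heuristic predicts that the length $\lambda_1(\Lambda)$ of a shortest nonzero vector is close to $\mathrm{gh}(\Lambda)$. For Haar-random lattices this follows from the work of Siegel [1] and Rogers [2]. Södergren [3] showed that the short vectors have Poisson statistics.

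Lattice cryptography uses modules of small rank $t$ over the integers of a cyclotomic field of large degree $d$. NTRU lattices, for example, have rank two. Gargava, Serban and Viazovska [4] showed that the $k$-th moment of the number of short vectors is asymptotically Poisson once $t$ exceeds a threshold of order $k^3\log\log k$. For the second moment they needed $t\ge27$. With Viglino [5], they proved the Gaussian heuristic for $t\ge11$. They remarked that their method might reach $t=3,4,5$, and that it needs $t>2$ for the second moment to exist. To our knowledge, the limit law of $\lambda_1$ was not known for any fixed rank.

This paper settles the problem for all $t\ge2$. If $\omega$ is the number of roots of unity in the field and $n=td$, then as $d\to\infty$,
$$
\Pr\Big[\frac1\omega\Big(\frac{\lambda_1(\Lambda)}{\mathrm{gh}(\Lambda)}\Big)^n>y\Big]\to e^{-y}\qquad(y\ge0).
$$
We also obtain the joint law of the subsequent short vectors and the expectation of $\log\lambda_1$. The latter enters the analysis of module lattice reduction by Ducas, Engelberts and de Perthuis [6] as a heuristic.

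### B. Lattices with polynomial modulus

In applications, lattices are defined by random congruences modulo $q$. For a fixed field and a prime ideal modulus of growing norm, their moments converge to the Haar moments [8]. Rubin [7] recently let the degree and the modulus grow together. For power-of-two fields and every $t\ge2$, he proved concentration of the Gaussian mass. His results do not lower the rank threshold of [5], and he leaves open whether a polynomial modulus suffices for the shortest vector. We show that it does.

### C. Higher moments vs. smoothed second moment

Only the first $t-1$ moments of the number of short vectors are finite. Hence the method of moments cannot give a limit law in fixed rank. We use two other steps.

First, we discard atypical vectors before counting pairs. This truncation is called smoothing in the second-moment analysis of hash functions [11], [12]. It makes the variance finite, and asymptotically Poisson, even when $t=2$.

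Second, we apply a small random matrix, chosen independently at each complex place. This preserves the law of the lattice. The pair estimates show that it moves the logarithmic volumes of the short vectors by asymptotically independent Gaussian steps. Together with the variance bound, this forces the Poisson law. The principle that invariance under independent displacements leads to Poisson processes appears in Liggett [13] and Ruzmaikina and Aizenman [14]. Biskup and Louidor [15] used it for the extremes of the Gaussian free field.

**Table I. Summary of results.**

| Statement | Earlier work | This paper |
|---|---|---|
| $\lambda_1=(1+o(1))\,\mathrm{gh}$ | $t\ge11$ [5] | $t\ge2$ (Corollary 13) |
| Limit law | finitely many moments [4] | $t\ge2$ (Theorem 11) |
| Mean of $\log\lambda_1$ | heuristic [6] | $t\ge2$ (Corollary 13) |
| $q$-ary lattices | fixed field [8]; Gaussian mass [7] | $q\ge d^{3t^2}$ (Theorem 14) |

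### D. Organization

Section II fixes notation and collects known estimates. Section III gives the one-point and two-point formulas. Section IV bounds the smoothed second moment. Sections V and VI contain the limit theorems for Haar-random and $q$-ary lattices. The proofs of the preparatory statements are in the appendices.

## II. Preparation

### A. Notation

Let $K=\mathbb Q(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity and $m\ge3$. Write $R$ for its ring of integers, $d=2D$ for its degree, $\Delta$ for its absolute discriminant and $\mathrm{Nm}$ for the norm. The group $\mu$ of roots of unity has order $\omega\le2m$.

The index $\sigma$ runs over one embedding from each conjugate pair, so $K_{\mathbb R}=K\otimes\mathbb R\cong\mathbb C^D$. A vector $v\in K_{\mathbb R}^t$ has components $v_\sigma\in\mathbb C^t$, and $\|v\|^2=\sum_\sigma|v_\sigma|^2$. Put $N=tD=n/2$.

A *module lattice* is a full lattice in $K_{\mathbb R}^t$ that is an $R$-submodule. Every nonzero vector $v$ of such a lattice has $v_\sigma\ne0$ for all $\sigma$.

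The rank $t\ge2$ is fixed, and asymptotics are for $d\to\infty$. Implied constants, and constants denoted $c>0$, depend only on $t$ and on any parameters declared fixed. All inequalities are asserted for large $d$.

### B. Arithmetic estimates

**Lemma 1.** We have $m=d^{1+o(1)}$ and $\Delta^{1/d}=d^{1+o(1)}$. The Dedekind zeta function satisfies $\zeta_K(3/2)=O(1)$.

These facts are known; see [4] for uniform bounds on $\zeta_K$. Appendix A gives a short proof.

For $\alpha\in K^\times$ with denominator ideal $\mathfrak d$, the absolute logarithmic Weil height is
$$
\mathrm{ht}(\alpha)=\frac1D\sum_\sigma\log^+|\sigma\alpha|+\frac1d\log\mathrm{Nm}\,\mathfrak d .
$$

**Proposition 2** (Amoroso and Dvornicich [16]). Every $\alpha\in K^\times\setminus\mu$ satisfies $\mathrm{ht}(\alpha)\ge(\log5)/12>1/8$.

### C. Lattices of rank one

Put $\tau=10(\log d+2)$.

**Proposition 3** (Regev and Stephens-Davidowitz [17]). If every sublattice of a lattice $Q\subset\mathbb R^d$ has covolume at least 1 in its span, then $\sum_{y\in Q}e^{-\pi\tau^2\|y\|^2}\le3/2$.

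A *line lattice* is a Euclidean lattice $Q$ of dimension $d$ that has an isometry with minimal polynomial $\Phi_m$. Rank-one $R$-submodules of $K_{\mathbb R}^t$ that are discrete are line lattices. The dual $Q^*$ of a line lattice is again one. Write $\kappa(Q)=\mathrm{covol}(Q)^{1/d}$.

**Lemma 4.** Let $Q$ be a line lattice and $\kappa=\kappa(Q)$. For $B\ge1$ and $\rho>0$,
$$
\sum_{y\in Q\setminus0}e^{-\pi B\tau^2\|y\|^2/\kappa^2}\le2^{-B},\qquad
\#\{y\in Q:\|y\|\le\rho\}\le\tfrac32e^{\pi\tau^2\rho^2/\kappa^2}.
$$

The lemma rests on the stability of line lattices, which is also used in [7, Lemma 2.1]. Its proof is in Appendix B.

## III. Random module lattices

### A. One-point formula

Let $G=\mathrm{SL}_t(K_{\mathbb R})$. The orbit $G\Lambda_0$ of any module lattice $\Lambda_0$ carries a unique invariant probability measure. We call a sample $\Lambda$ from it *Haar-random*. All our estimates are uniform in $\Lambda_0$, so the limit theorems also hold for mixtures of orbits. This includes the invariant measure on the space of all module lattices of given covolume used in [5].

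For $v\in\Lambda\setminus0$, define
$$
V(v)=\frac{\mathrm{vol}\{w:\|w\|\le\|v\|\}}{\omega\,\mathrm{covol}(\Lambda)},\qquad x(v)=\log V(v).
$$
These quantities are unchanged when the lattice and the vector are scaled together. We scale $\Lambda$ to covolume $\Omega=(\pi e)^N$, and we write $dv$ for Lebesgue measure divided by $\Omega$. Then $x$ is a function on $K_{\mathbb R}^t\setminus0$, namely
$$
x(v)=N\log(\|v\|^2/s_0),\qquad s_0=e(\omega N!)^{1/N}=N+O(\log d).
$$
The image of $dv$ under $x$ is $\omega e^x\,dx$. Put $I(\varphi)=\int\varphi(x)e^x\,dx$.

We work in the window
$$
\mathcal W=\{v\ne0:|x(v)|\le2\log N\},
$$
on which $\|v\|^2=N+O(\log d)$.

Siegel's mean value theorem, in its number field form [4, Section 2], states that for Borel $f\ge0$,
$$
\mathbb E\sum_{v\in\Lambda\setminus0}f(v)=\int f(v)\,dv. \tag{1}
$$

### B. Two-point formula

The *content* of $v\in\Lambda\setminus0$ is the integral ideal $\mathfrak c(v)$ such that $\Lambda\cap Kv=\mathfrak c(v)^{-1}v$.

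Suppose $t=2$. Let $L=K_{\mathbb R}v$, where all $v_\sigma\ne0$, and let $Q$ be an $R$-stable lattice in $L^\perp$. Define the measure
$$
\nu_{L,Q}=\frac{\mathrm{covol}(Q)}{\Omega}\sum_{y\in Q\setminus0}\mathrm{Leb}_{y+L}.
$$

**Proposition 5.** There are numbers $0\le c_{\mathfrak c}\le(\mathrm{Nm}\,\mathfrak c)^{-t}$ with $\sum_{\mathfrak c}c_{\mathfrak c}=1$, and measures $\nu_{v,\mathfrak c}$, such that for Borel $f,F\ge0$,
$$
\mathbb E\sum_{v:\,\mathfrak c(v)=\mathfrak c}f(v)=c_{\mathfrak c}\int f(v)\,dv, \tag{2}
$$
$$
\mathbb E\sum_{v:\,\mathfrak c(v)=\mathfrak c}\ \sum_{w\in\Lambda\setminus Kv}F(v,w)=c_{\mathfrak c}\iint F(v,w)\,d\nu_{v,\mathfrak c}(w)\,dv. \tag{3}
$$
If $t\ge3$, then $\nu_{v,\mathfrak c}=dw$. If $t=2$, then $\nu_{v,\mathfrak c}=\nu_{L,Q}$, where $L=K_{\mathbb R}v$ and $Q$ is a line lattice of covolume $\Omega/\mathrm{covol}(\mathfrak c^{-1}v)$.

For $t\ge3$, this is essentially the Rogers formula of [4]. Appendix C proves all cases by unfolding. The relevant fact is that, given $v$, the position of each other coset along $L$ is uniform, as for the output of a random linear hash function.

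## IV. Smoothed second moment

### A. Typical vectors

Put
$$
\hat v=\sqrt N\,v/\|v\|,\qquad a_\sigma(v)=|v_{\sigma,1}|^2-|v_{\sigma,2}|^2,\qquad b_\sigma(v)=|v_{\sigma,1}|^2+|v_{\sigma,2}|^2,
$$
and $C(v,w)=\sum_\sigma a_\sigma(v)a_\sigma(w)$. We call $v$ *typical* if the following conditions hold.

- **T1.** $\max_\sigma|\hat v_\sigma|^2\le d^{1/8}$.
- **T2.** $D^{-1}\sum_\sigma|\hat v_\sigma|^{-2}\le d^{3/4}$.
- **T3.** Both $\sum_\sigma a_\sigma(\hat v)^2$ and $\sum_\sigma b_\sigma(\hat v)$ lie within $d^{7/8}$ of $d$.

A lattice vector $v$ is *good* if it is typical and $\mathrm{Nm}\,\mathfrak c(v)\le d^4$. Goodness and $x(v)$ depend only on the orbit $\mu v$. From now on, an *orbit* in $\Lambda$ means a set $\mu v$ with $v\ne0$. Let
$$
\theta=\Pr[\text{a uniformly random direction is typical}]\sum_{\mathrm{Nm}\,\mathfrak c\le d^4}c_{\mathfrak c}.
$$

**Lemma 6.** $\theta=1-O(d^{-9/8})$.

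*Proof.* By Lemma 1,
$$
\sum_{\mathrm{Nm}\,\mathfrak c>d^4}c_{\mathfrak c}\le d^{-2}\zeta_K(3/2)=O(d^{-2}).
$$

Realize the direction as that of a vector $Y$ with independent complex Gaussian coordinates, each of mean square 1. Then $\mathbb E\,a_\sigma(Y)^2=\mathbb E\,b_\sigma(Y)=2$, and these variables have all moments. By eighth moments, outside an event of probability $O(d^{-2})$, each of
$$
\|Y\|^2,\qquad \sum_\sigma a_\sigma(Y)^2,\qquad \sum_\sigma b_\sigma(Y)
$$
is within $d^{3/4}$ of its mean. The same probability bound holds for the failure of $\max_\sigma|Y_\sigma|^2\le d^{1/8}/2$. These estimates give T1 and T3.

The variable $|Y_\sigma|^2$ has the Gamma distribution of shape $t\ge2$, so $\mathbb E|Y_\sigma|^{-3}<\infty$. By convexity, $D^{-1}\sum_\sigma|Y_\sigma|^{-2}$ has a bounded moment of order $3/2$. It therefore exceeds $d^{3/4}/2$ with probability $O(d^{-9/8})$. This gives T2. ∎

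### B. Pairs on the same line

These pairs make the unsmoothed second moment diverge when $t=2$. After smoothing, they are negligible.

**Lemma 7.** The expected number of pairs of good vectors $v,w\in\Lambda\cap\mathcal W$ with $w\in Kv\setminus\mu v$ is at most $e^{-cd}$.

*Proof.* Fix $\mathfrak c=\mathfrak c(v)$ with $\mathrm{Nm}\,\mathfrak c\le d^4$. Write $w=\alpha v$ with $\alpha\in\mathfrak c^{-1}\setminus\mu$. Condition T1 for $w$ and T2 for $v$ give
$$
\sum_\sigma|\sigma\alpha|^2=\sum_\sigma\frac{|w_\sigma|^2}{|v_\sigma|^2}\le2d^{1/8}\cdot Dd^{3/4}=d^{15/8}.
$$
The line lattice $\mathfrak c^{-1}\subset\mathbb C^D$ has covolume $2^{-D}\sqrt\Delta/\mathrm{Nm}\,\mathfrak c$, so $\kappa(\mathfrak c^{-1})^2=d^{1+o(1)}$. By Lemma 4, $\alpha$ lies in a set of size at most $\exp(d^{7/8+o(1)})$. This set depends only on $\mathfrak c$.

Fix such an $\alpha$. Let $\mathcal B=\{v:x(v)\le2\log N\}\cup\{0\}$. This is a ball of $dv$-measure $\omega N^2$; call its radius $\rho$. As in [4], the set $\{v:v,\alpha v\in\mathcal B\}$ lies in the ellipsoid $\|v\|^2+\|\alpha v\|^2\le2\rho^2$. The measure of this ellipsoid is $\omega N^2J^{-t}$, where
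$$
J=\prod_\sigma\frac{1+|\sigma\alpha|^2}{2}=|\mathrm{Nm}\,\alpha|^{1/2}\prod_\sigma\cosh\log|\sigma\alpha|.
$$

The denominator of $\alpha$ divides $\mathfrak c$. Hence $|\mathrm{Nm}\,\alpha|\ge d^{-4}$, and Proposition 2 gives $D^{-1}\sum_\sigma\big|\log|\sigma\alpha|\big|\ge1/8$. Convexity of $\log\cosh$ now gives $J\ge d^{-2}\cosh(1/8)^D$.

Apply (2), sum over $\alpha$, and use $\sum c_{\mathfrak c}=1$. ∎

### C. Pairs on different lines

For $t=2$, the measure $\nu_{v,\mathfrak c}$ is singular. We show that it behaves like $dw$ on the functions we need. Put $\delta=\exp(-d^{1/5})$, and note that
$$
\int e^{-z\|w\|^2}\,dw=(ez)^{-N}\qquad(\mathrm{Re}\,z>0).
$$

**Lemma 8.** Let $t=2$ and $\kappa(Q^*)\ge d^{1/9}$. For $z=1+iu$ with $u$ real,
$$
e^N\int e^{-z\|w\|^2}\,d\nu_{L,Q}(w)=
\begin{cases}(1+O(\delta))\,z^{-N}&\text{if }|u|\le1,\\ O(|z|^{-D})&\text{for all }u.\end{cases}
$$

*Proof.* Here $N=2D$. Integrating along $L$ shows that the left side equals $(\pi z)^{-D}\Theta(z)$, where
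$$
\Theta(z)=\mathrm{covol}(Q)\sum_{y\in Q\setminus0}e^{-z\|y\|^2}.
$$
By Poisson summation,
$$
\Theta(z)=(\pi/z)^D\sum_{y\in Q^*}e^{-\pi^2\|y\|^2/z}-\mathrm{covol}(Q).
$$

Let $|u|\le1$, so that $\mathrm{Re}(1/z)\ge1/2$. Apply Lemma 4 to $Q^*$ with
$$
B=\frac{\pi\kappa(Q^*)^2}{2\tau^2}\ge d^{2/9-o(1)}.
$$
The nonzero terms of the sum total at most $2^{-B}\le\delta$ in absolute value. Also $\mathrm{covol}(Q)\le d^{-d/9}$ and $|\pi/z|\ge1$. Thus $\Theta(z)=(\pi/z)^D(1+O(\delta))$, which is the first claim.

The second claim follows from $|\Theta(z)|\le\Theta(1)$. ∎

**Lemma 9.** Let $v\in\mathcal W$ be typical, let $\mathrm{Nm}\,\mathfrak c\le d^4$, and put $\nu=\nu_{v,\mathfrak c}$ and $\delta'=\exp(-d^{1/6})$. For every Borel $\varphi\ge0$ supported in $[-2\log N,2\log N]$,
$$
\int\varphi(x(w))\,d\nu(w)=(1+O(\delta'))\,\omega I(\varphi). \tag{4}
$$
Moreover,
$$
\nu\{w\in\mathcal W:|C(v,w)|>d^{3/4}\}\le\delta'. \tag{5}
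$$

*Proof.* For $t\ge3$, equation (4) holds without error. Let $t=2$. Then
$$
\kappa(Q^*)^d=\frac{\mathrm{covol}(\mathfrak c^{-1}v)}{\Omega}
=\frac{2^{-D}\sqrt\Delta}{(\pi e)^d\,\mathrm{Nm}\,\mathfrak c}\prod_\sigma|v_\sigma|^2 .
$$
The geometric mean of the $|v_\sigma|^2$ is at least their harmonic mean. So T2 and Lemma 1 give
$$
\kappa(Q^*)\ge d^{1/8-o(1)}. \tag{6}
$$

Push the measures $e^{N-\|w\|^2}d\nu$ and $e^{N-\|w\|^2}dw$ forward by $w\mapsto s=\|w\|^2$. The second image is the Gamma distribution of shape $N$, with Fourier transform $(1+iu)^{-N}$. By Lemma 8, the two Fourier transforms differ in $L^1(du)$ by
$$
O(\delta)+O\Big(\int_1^\infty(1+u^2)^{-D/2}\,du\Big)=O(\delta).
$$
Hence both images have densities, and these differ uniformly by $O(\delta)$. For $s=N+O(\log d)$, the Gamma density is at least $c/\sqrt N$. On the window, the ratio of the two densities is therefore $1+O(\delta\sqrt N)$. This proves (4).

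We prove (5) for all $t\ge2$. We have $|a_\sigma(v)|\le2d^{1/8}$ and $\sum_\sigma a_\sigma(v)^2\le2d$. For $\beta=\pm d^{-1/2}$, define a positive diagonal $K_{\mathbb R}$-linear map $g$ by
$$
\|gw\|^2=\|w\|^2-\beta C(v,w).
$$
Its diagonal entries are uniformly $1+o(1)$. Its real determinant is $\prod_\sigma(1-\beta^2a_\sigma(v)^2)\ge c$. We claim that
$$
\int e^{-\|gw\|^2}\,d\nu(w)\le\frac{2e^{-N}}{\det_{\mathbb R}g}=O(e^{-N}). \tag{7}
$$

For $t\ge3$, this is a change of variables. For $t=2$, the image of $\nu_{L,Q}$ under $g$ is $(\det_{\mathbb R}g)^{-1}\nu_{gL,Q'}$, where $Q'$ is the projection of $gQ$ onto $(gL)^\perp$. This is a line lattice with $\kappa(Q')\le2\kappa(Q)$. By (6), Lemma 8 applies to $Q'$ at $z=1$, and (7) follows.

On the set in (5), one of the two choices of $\beta$ gives $\|gw\|^2\le N+O(\log d)-d^{1/4}$. By (7), this set has measure at most $d^{O(1)}\exp(-d^{1/4})\le\delta'$. ∎

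### D. Variance and decorrelation

For a Borel function $\varphi:\mathbb R\to[0,1]$ supported in $[-2\log N,2\log N]$, put
$$
S_\varphi=\sum_{\text{good orbits }\mu v}\varphi(x(v)).
$$

**Theorem 10.** We have
$$
\mathbb ES_\varphi=\theta I(\varphi),\qquad
\mathrm{Var}\,S_\varphi\le I(\varphi^2)+O(d^{-9/8})I(\varphi)^2+e^{-cd}. \tag{8}
$$
With probability $1-o(1)$, any two good vectors $v,w\in\Lambda\cap\mathcal W$ in different orbits satisfy $|C(v,w)|\le d^{3/4}$.

*Proof.* The mean follows from (2), since typicality depends only on the direction. Write $S_\varphi^2$ as $\omega^{-2}$ times a sum over pairs of good vectors, and take expectations.

- Pairs with $w\in\mu v$ contribute $\theta I(\varphi^2)$.
- The other pairs with $w\in Kv$ contribute at most $e^{-cd}$, by Lemma 7.
- Pairs with $w\notin Kv$ contribute at most $\theta(1+O(\delta'))I(\varphi)^2$. Here we drop the requirement that $w$ be good and apply (3) and (4).

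Subtracting $\theta^2I(\varphi)^2$ and using Lemma 6 gives (8).

By Lemma 7, (3) and (5), the expected number of pairs violating the last assertion is at most $e^{-cd}+\omega N^2\delta'=o(1)$. ∎

## V. Short vectors: Haar-random case

Let $V_1\le V_2\le\cdots$ be the values of $V$ on the orbits of $\Lambda$, listed with multiplicity.

**Theorem 11.** Fix $t\ge2$ and $k\ge1$. Let $\Lambda$ be a Haar-random module lattice of rank $t$ over a cyclotomic field of degree $d$. As $d\to\infty$, the vector $(V_1,\dots,V_k)$ converges in distribution to the first $k$ points of a Poisson process of rate one on $(0,\infty)$.

We first construct the random displacement. Fix $T>0$ and put $\varepsilon=\sqrt{T/D}$. Take independent uniform signs $\xi_\sigma$, independent of $\Lambda$. Define $g\in G$ by
$$
g_\sigma=\mathrm{diag}(e^{\varepsilon\xi_\sigma/2},e^{-\varepsilon\xi_\sigma/2},1,\dots,1).
$$

Fix a continuous function $h:\mathbb R\to[0,1]$ with compact support. Let $Z$ be normal with mean $T$ and variance $2T$, and put $p(x)=\mathbb Eh(x+Z)$. Since $\mathbb Ee^{-Z}=1$,
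$$
I(p)=I(h),\qquad \sup p\le\eta_T:=(4\pi T)^{-1/2}\int h(x)\,dx. \tag{9}
$$

**Lemma 12.** Fix $j\ge1$ and $\ell>0$. Let $v_1,\dots,v_j$ be typical vectors with $|x(v_i)|\le\ell$, and with $|C(v_i,v_{i'})|\le d^{3/4}$ for $i\ne i'$. Uniformly over such tuples,
$$
\mathbb E_g\prod_{i=1}^j\big(1-h(x(gv_i))\big)=\prod_{i=1}^j\big(1-p(x(v_i))\big)+o(1).
$$

*Proof.* It suffices to treat sequences of tuples along which each $x(v_i)$ converges. We have
$$
\|gv_i\|^2-\|v_i\|^2=\sinh\varepsilon\sum_\sigma\xi_\sigma a_\sigma(v_i)+(\cosh\varepsilon-1)\sum_\sigma b_\sigma(v_i).
$$
By T3, the second term tends to $T$, and the variance of the first term tends to $2T$.

For $i\ne i'$, the covariance of the first terms is $(\sinh\varepsilon)^2C(v_i,v_{i'})=O(d^{-1/4})$. By T1, each summand is $O(d^{-3/8})$. The multivariate Lindeberg theorem shows that the $j$ differences converge jointly to independent copies of $Z$.

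Finally, $\|v_i\|^2\sim N$ and
$$
x(gv_i)-x(v_i)=N\log\Big(1+\frac{\|gv_i\|^2-\|v_i\|^2}{\|v_i\|^2}\Big).
$$
So these increments have the same joint limit. ∎

*Proof of Theorem 11.* Put
$$
\Psi(\Lambda)=\prod_{\text{orbits }\mu v}\big(1-h(x(v))\big).
$$
We show that $\mathbb E\Psi(\Lambda)\to e^{-I(h)}$.

The lattices $g\Lambda$ and $\Lambda$ have the same law. Fix $\ell>0$, and let $\mathcal S$ be the set of good orbits of $\Lambda$ with $|x(v)|\le\ell$. Put $\epsilon_\ell=\int_{|x|>\ell}p(x)e^x\,dx$.

*Step 1: orbits outside $\mathcal S$.* By (1), the sum of $h(x(gv))$ over all orbits has expectation $I(h)$. By Lemma 12 with $j=1$, together with (8) and (9), the sum over $\mathcal S$ has expectation $I(h)-\epsilon_\ell+o(1)$. The remaining orbits therefore contribute $\epsilon_\ell+o(1)$. Consequently,
$$
\Big|\mathbb E\Psi(\Lambda)-\mathbb E\prod_{\mathcal S}\big(1-h(x(gv))\big)\Big|\le\epsilon_\ell+o(1).
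$$

*Step 2: independent displacements.* The size of $\mathcal S$ is tight, because $\mathbb E|\mathcal S|\le e^\ell$. By Theorem 10, representatives of the orbits in $\mathcal S$ satisfy the hypotheses of Lemma 12 with probability $1-o(1)$. Conditioning on $\Lambda$ gives
$$
\mathbb E\prod_{\mathcal S}\big(1-h(x(gv))\big)=\mathbb E\prod_{\mathcal S}\big(1-p(x(v))\big)+o(1).
$$

*Step 3: concentration.* Let $S=S_\varphi$ with $\varphi=p\mathbf 1_{[-\ell,\ell]}$. Since $|e^{-y}-(1-y)|\le y^2$ on $[0,1]$,
$$
\Big|\prod_{\mathcal S}\big(1-p(x(v))\big)-e^{-S}\Big|\le\sum_{\mathcal S}p(x(v))^2\le\eta_TS.
$$
By (8) and (9),
$$
\mathbb ES=I(h)-\epsilon_\ell+o(1),\qquad \mathrm{Var}\,S\le\eta_TI(h)+o(1).
$$

Combining the three steps, we obtain
$$
\limsup_{d\to\infty}\big|\mathbb E\Psi(\Lambda)-e^{-I(h)}\big|\le2\epsilon_\ell+\eta_TI(h)+\sqrt{\eta_TI(h)}.
$$
Let $\ell\to\infty$ and then $T\to\infty$. The right side tends to zero.

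Taking $h=1-e^{-f}$, with $f\ge0$ continuous and compactly supported, gives convergence of Laplace functionals. Thus the points $\log V_i$ converge in distribution, in the vague topology, to a Poisson process of intensity $e^x\,dx$. By (1),
$$
\Pr[V_1\le y]\le y, \tag{10}
$$
so no points escape to $-\infty$. Hence the first $k$ points converge jointly. The substitution $y=e^x$ finishes the proof. ∎

**Corollary 13.** For every fixed $t\ge2$ and every $y\ge0$,
$$
\Pr\big[(\lambda_1/\mathrm{gh})^n>\omega y\big]\to e^{-y}.
$$
In particular, $\lambda_1/\mathrm{gh}=\omega^{1/n}(1+O(1/n))$ in probability. Moreover, with $\gamma$ denoting Euler's constant,
$$
\mathbb E\log\frac{\lambda_1}{\mathrm{gh}}=\frac{\log\omega-\gamma+o(1)}{n}.
$$

*Proof.* We have $V_1=\omega^{-1}(\lambda_1/\mathrm{gh})^n$, and the logarithm of a standard exponential variable has mean $-\gamma$. It remains to check that $\log V_1$ is uniformly integrable.

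The lower tail is controlled by (10). For $1\le x\le2\log N$, apply Chebyshev's inequality and (8) with $\varphi=\mathbf 1_{[x-1,x]}$. This gives
$$
\Pr[\log V_1>x]=O(e^{-x}+d^{-9/8}).
$$
Minkowski's theorem gives $V_1\le2^n$. So for fixed $a\ge1$,
$$
\mathbb E(\log V_1-a)_+\le O(e^{-a})+O\big(n(N^{-2}+d^{-9/8})\big)=O(e^{-a})+o(1).\qquad∎
$$

*Remark 1.* For $t\ge11$, it was shown in [5] that $\omega^{-1/n}\lambda_1/\mathrm{gh}$ lies within $(\log\log\omega)/n$ of 1 with probability tending to one. Corollary 13 extends this to $t\ge2$ and identifies the fluctuation.

## VI. Short vectors: $q$-ary case

Fix $1\le r<t$. For a prime $q$ and a matrix $A\in(R/qR)^{r\times(t-r)}$, put
$$
\Lambda_A=\{(v',v'')\in R^{t-r}\times R^r:v''\equiv Av'\bmod q\}.
$$
These are the Module-SIS lattices in systematic form. For $t=2$ they have the form of NTRU lattices.

**Theorem 14.** Let $q=q(d)\ge d^{3t^2}$ be prime, and let $A$ be uniformly random. Then $(V_1,\dots,V_k)$ for $\Lambda_A$ has the same limit as in Theorem 11. In particular,
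$$
\Pr\big[(\lambda_1/\mathrm{gh})^n>\omega y\big]\to e^{-y}.
$$

We use Hecke equidistribution [9]. Versions uniform in the field were developed by de Boer, Page, Toma and Wesolowski [10] and by Rubin [7].

Let $X=GR^t$, with its invariant probability measure. For $\Lambda\in X$, define
$$
\mathcal H(\Lambda)=\{q^{-r/t}\Lambda':\Lambda'\subset\Lambda\text{ a submodule},\ \Lambda/\Lambda'\cong(R/qR)^r\}.
$$
This set lies in $X$. Indeed, $\mathrm{SL}_t(R)$ surjects onto $\mathrm{SL}_t(R/qR)$, so it acts transitively on these submodules of $R^t$. One of them is $R^{t-r}\oplus qR^r$.

Let $\mathcal T_q$ be the operator that averages a function over $\mathcal H(\Lambda)$. It commutes with $G$, and hence preserves the invariant measure.

**Lemma 15.** If $q\nmid m$, then $\mathcal T_q$ has norm at most $2^dq^{-d/4}$ on the functions of mean zero in $L^2(X)$.

Appendix D deduces this from known local bounds.

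*Proof of Theorem 14.* By Lemma 1, $q>m$. Put $\eta=1/(N\log N)$ and
$$
\mathcal U=\{g\in G:\|g_\sigma-1\|_{\rm op}\le\eta\text{ for all }\sigma\}.
$$
The map $g\mapsto gR^t$ is injective on $\mathcal U$. To see this, suppose $g^{-1}g'\in\mathrm{SL}_t(R)$. The entries of $g^{-1}g'-1$ are then algebraic integers with all conjugates of modulus less than 1, so they vanish.

Give $G$ the product of $D$ copies of a fixed Haar measure on $\mathrm{SL}_t(\mathbb C)$. Siegel's volume formula [18] states that
$$
\mathrm{vol}(G/\mathrm{SL}_t(R))=C_t^D\,\Delta^{(t^2-1)/2}\prod_{j=2}^t\zeta_K(j),
$$
where $C_t$ does not depend on $K$. Also $\mathrm{vol}(\mathcal U)\ge(c\eta)^{(t^2-1)d}$.

Let $g$ be uniform on $\mathcal U$, and let $f_0$ be the density of $gR^t$ on $X$. By Lemma 1,
$$
\|f_0\|_2^2=\frac{\mathrm{vol}(G/\mathrm{SL}_t(R))}{\mathrm{vol}(\mathcal U)}\le d^{(3/2+o(1))(t^2-1)d}.
$$

Let $\Lambda'$ be uniform on $\mathcal H(R^t)$ and independent of $g$. Then $g\Lambda'$ has density $\mathcal T_q^*f_0$. Lemma 15 gives
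$$
\|\mathcal T_q^*f_0-1\|_1\le2^dq^{-d/4}\|f_0\|_2\le d^{-(3/4-o(1))d}.
$$
So $g\Lambda'$ is within total variation distance $o(1)$ of a Haar-random lattice. Applying $g$ changes each $\log V_i$ by $O(n\eta)=o(1)$. Hence the conclusion of Theorem 11 holds for $\Lambda'$.

Finally, $\Lambda'$ corresponds to independent uniform subspaces of dimension $t-r$ in $(R/\mathfrak p)^t$, one for each $\mathfrak p\mid q$. Each is a graph over the first $t-r$ coordinates with probability $1-O(1/q)$. Conditional on all of them being graphs, $q^{r/t}\Lambda'$ has the law of $\Lambda_A$. The two laws therefore differ by $O(d/q)=o(1)$ in total variation. ∎

*Remark 2.* The exponent $3t^2$ is not optimized, and it does not reach the moduli of deployed schemes. The theorem concerns uniform $A$, and not keys generated with a planted short vector.

## VII. Conclusion

We have determined the limit law of the shortest vectors of random cyclotomic module lattices in every fixed rank $t\ge2$. This was done for the Haar measure (Theorem 11) and for a polynomial prime modulus (Theorem 14). The limit is the same as for unstructured lattices, except that vectors are counted in orbits of $\omega$ rather than in pairs.

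Two questions remain. One is the smallest modulus for which Theorem 14 holds. The other is rank one, where the mean number of short vectors is known [21] but Proposition 5 has no counterpart.

## Appendix A: Proof of Lemma 1

Let $w(m)$ be the number of prime divisors of $m$, so that $2^{w(m)}=m^{o(1)}$. We have
$$
d=m\prod_{p\mid m}(1-1/p),\qquad\Delta^{1/d}=m\prod_{p\mid m}p^{-1/(p-1)}.
$$
Every factor in these products lies in $[1/2,1]$. This gives the first two claims.

Next, $\log\zeta_K(3/2)\le2\sum_{\mathfrak p}(\mathrm{Nm}\,\mathfrak p)^{-3/2}$. If $p\nmid m$, the primes above $p$ number at most $d$, and their common norm is $1$ modulo $m$. Different $p$ give different norms. These primes contribute at most $2d\sum_{j\ge1}(jm)^{-3/2}=o(1)$.

If $p\mid m$, write $m=p^am_p$ with $p\nmid m_p$. There are at most $m_p$ primes above $p$, each of norm greater than $m_p$. They contribute at most $2m_p^{-1/2}$. Since $m_p\ge\sqrt m$ for all but at most one $p$, the total is at most $2+2w(m)m^{-1/4}=O(1)$. ∎

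## Appendix B: Proof of Lemma 4

Consider the nonzero sublattices of $Q$ that minimize $\mathrm{covol}^{1/\dim}$. The standard inequality
$$
\mathrm{covol}(Q_1\cap Q_2)\,\mathrm{covol}(Q_1+Q_2)\le\mathrm{covol}(Q_1)\,\mathrm{covol}(Q_2)
$$
shows that the sum of two minimizers is a minimizer. So there is a unique largest minimizer, and every isometry of $Q$ preserves it. Since $\Phi_m$ is irreducible, this sublattice has dimension $d$, and hence equals $Q$.

Proposition 3 therefore applies to $Q/\kappa$ and gives
$$
\sum_{y\in Q\setminus0}e^{-\pi\tau^2\|y\|^2/\kappa^2}\le\tfrac12.
$$
The first claim follows from $\sum a_i^B\le(\sum a_i)^B$ for $a_i\ge0$. For the second, bound each term with $\|y\|\le\rho$ below by $e^{-\pi\tau^2\rho^2/\kappa^2}$. ∎

## Appendix C: Proof of Proposition 5

Let $\Gamma$ be the stabilizer of $\Lambda_0$ in $G$. If $v_0\in\Lambda_0$ has content $\mathfrak c$, then $\Lambda_0=\mathfrak c^{-1}v_0\oplus M$, with $M$ projective of rank $t-1\ge1$. By Steinitz's theorem, the isomorphism class of $M$ depends only on $\Lambda_0$ and $\mathfrak c$.

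Any two vectors of content $\mathfrak c$ are thus related by an automorphism of $\Lambda_0$. Multiplying a rank-one summand of $M$ by a unit corrects its determinant to 1. So $\Gamma$ acts transitively on these vectors.

Put $L_0=K_{\mathbb R}v_0$. The stabilizer of $v_0$ in $G$ is the unimodular group
$$
H=\mathrm{SL}_{t-1}(K_{\mathbb R})\ltimes\mathrm{Hom}_{K_{\mathbb R}}(K_{\mathbb R}^t/L_0,L_0).
$$
It contains $\Gamma\cap H=\mathrm{SL}(M)\ltimes\mathrm{Hom}_R(M,\mathfrak c^{-1}v_0)$ as a lattice. The space $G/H$ is the set of vectors with all components nonzero, and $dv$ is an invariant measure on it.

Unfolding $G/\Gamma$ to $G/(\Gamma\cap H)$ gives a constant $c_{\mathfrak c}$ such that, for Borel $\Xi\ge0$,
$$
\mathbb E\sum_{v:\,\mathfrak c(v)=\mathfrak c}\Xi(v,\Lambda)=c_{\mathfrak c}\int\mathbb E_b\,\Xi(v,g_vb\Lambda_0)\,dv. \tag{11}
$$
Here $g_v\in G$ satisfies $g_vv_0=v$, and $b$ is uniform on $H/(\Gamma\cap H)$.

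This proves (2), and (1) then gives $\sum c_{\mathfrak c}=1$. Vectors of content $\mathfrak c$ lie in $\mathfrak c\Lambda$, which is Haar-random of covolume $(\mathrm{Nm}\,\mathfrak c)^t\Omega$. Siegel's theorem for $\mathfrak c\Lambda$ gives $c_{\mathfrak c}\le(\mathrm{Nm}\,\mathfrak c)^{-t}$.

Now fix $v$, and put $\Lambda=g_vb\Lambda_0$ and $L=K_{\mathbb R}v$. Then $\Lambda\cap L=\mathfrak c^{-1}v$. Let $Q$ be the orthogonal projection of $\Lambda$ onto $L^\perp$. It is an $R$-module of covolume $\Omega/\mathrm{covol}(\mathfrak c^{-1}v)$.

Given $Q$, the lattice $\Lambda$ is obtained from a fixed one by the shear $w\mapsto w+\phi(\bar w)$, where $\bar w$ is the projection of $w$ onto $L^\perp$. The map $\phi$ is uniform on the torus
$$
\mathrm{Hom}_{K_{\mathbb R}}(L^\perp,L)\big/\mathrm{Hom}_R(Q,\mathfrak c^{-1}v).
$$
For $y\in Q\setminus0$, all components of $y$ are nonzero. So $\phi\mapsto\phi(y)$ is a surjective homomorphism from this torus onto $L/\mathfrak c^{-1}v$. The points of $\Lambda$ above $y$ therefore form a uniformly random coset of $\mathfrak c^{-1}v$ in $y+L$. Hence
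$$
\mathbb E\Big[\sum_{w\in\Lambda\setminus Kv}F(v,w)\ \Big|\ Q\Big]
=\frac{\mathrm{covol}(Q)}{\Omega}\sum_{y\in Q\setminus0}\int_{y+L}F(v,\cdot)\,d\mathrm{Leb}.
$$

If $t=2$, then $Q$ is a line lattice that does not depend on $b$. If $t\ge3$, then $Q$ is Haar-random of rank $t-1\ge2$, and Siegel's theorem turns the average of the right side into $\int F(v,w)\,dw$. In both cases, (11) gives (3). ∎

## Appendix D: Proof of Lemma 15

Let $\mathbb A$ be the adele ring of $K$. Consider $L^2(\mathrm{GL}_t(K)\backslash\mathrm{GL}_t(\mathbb A)/\mathbb R_{>0})$, and let $\mathcal L$ be the orthogonal complement of its $\mathrm{SL}_t(\mathbb A)$-invariant functions. By strong approximation, $\mathcal L$ has no nonzero $\mathrm{SL}_t(K_{\mathfrak p})$-invariant vector, for any prime $\mathfrak p$.

The $\mathrm{GL}_t(\hat R)$-invariant functions are the functions on the space $\mathcal Y$ of all module lattices up to positive scalars. On these, $\mathcal T_q=\prod_{\mathfrak p\mid q}\mathcal T_{\mathfrak p}$. Here $\mathcal T_{\mathfrak p}$ averages over the double coset of
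$$
a=\mathrm{diag}(1,\dots,1,\varpi,\dots,\varpi),
$$
where the uniformizer $\varpi$ occurs $r$ times. Put $P=\mathrm{Nm}\,\mathfrak p$.

- Let $t\ge3$. Oh's theorem [19, Theorem 1.1], applied with one root, states the following. In a unitary representation of $\mathrm{GL}_t(K_{\mathfrak p})$ without nonzero $\mathrm{SL}_t(K_{\mathfrak p})$-invariant vectors, spherical unit vectors satisfy $|\langle af,f'\rangle|\le2P^{1/2}/(P+1)$.
- Let $t=2$. The spectrum of $\mathcal L$ is cuspidal or unitary Eisenstein. The Satake parameters have modulus at most $P^{1/4}$ in the first case, by Gelbart and Jacquet [20, Theorem 9.3], and modulus 1 in the second. So $\|\mathcal T_{\mathfrak p}\|\le2P^{3/4}/(P+1)$.

In both cases, $\|\mathcal T_{\mathfrak p}\|\le2P^{-1/4}$ on the spherical vectors of $\mathcal L$. There are at most $d$ primes above $q$, and the product of their norms is $q^d$. Hence $\|\mathcal T_q\|\le2^dq^{-d/4}$ on these vectors.

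It remains to pass to $X$. Let $\mathcal Z$ be a small neighbourhood of 1 in the norm-one subgroup of $K_{\mathbb R}^\times$. The map $(z,\Lambda)\mapsto z\Lambda$ from $\mathcal Z\times X$ to $\mathcal Y$ is injective, because $z\Lambda=z'\Lambda'$ forces $(z/z')^t$ into the discrete group $R^\times$. It preserves measure up to a constant and commutes with $\mathcal T_q$.

Extend a function $f$ of mean zero on $X$ by $z\Lambda\mapsto f(\Lambda)$, and by zero elsewhere. The extension has mean zero on every $G$-orbit, so it lies in $\mathcal L$. The bound follows. ∎
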